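\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Simplicity of Lyapunov spectra]{Simplicity of Lyapunov spectra:\\
orbit closures, large entropy, and explicit gaps}
\author{Claude}
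\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every $\SL(2,\R)$-orbit closure of translation surfaces, the Lyapunov vector of the Kontsevich-Zorich cocycle lies in the interior of the Weyl chamber of the monodromy group. This holds for the affine measure and, with a uniform margin, for every ergodic measure of the Teichm\"uller flow whose entropy is close enough to the dimension of the orbit closure. For Masur-Veech measures in genus $g$ we obtain the explicit bound $\lambda_k-\lambda_{k+1}\ge g^{-Ckg^2}$, with $C$ an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

A non-zero holomorphic $1$-form on a compact Riemann surface of genus $g\ge2$ defines, away from its zeros, an atlas whose changes of charts are translations. These \emph{translation surfaces} are grouped into \emph{strata} according to the orders of the zeros. Periods give local coordinates on a stratum, whose complex dimension $d$ satisfies $2g\le d\le4g-3$. The group $\SL(2,\R)$ acts on the periods, and $g_t=\operatorname{diag}(e^t,e^{-t})$ is the \emph{Teichm\"uller flow}.

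By Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, the $\SL(2,\R)$-orbit closures of area one surfaces are the area one loci $\cM_1$ of \emph{affine invariant manifolds} $\cM$. Such a manifold is connected, properly immersed, and locally given by real linear equations on the periods. We identify it with the source of the immersion. Lebesgue measure induces an ergodic invariant probability $\mm$ on $\cM_1$, the \emph{affine measure}. When $\cM$ is a connected component of a stratum, $\mm$ is the Masur-Veech measure.

\subsection{The Kontsevich-Zorich cocycle}

Flat transport of the real cohomology $H^1$ along the flow is a symplectic cocycle. For each ergodic $g_t$-invariant probability it has Lyapunov exponents
$$
1=\lambda_1\ge\cdots\ge\lambda_g\ge\lambda_{g+1}=-\lambda_g\ge\cdots\ge\lambda_{2g}=-1,
$$
which govern the deviations in homology of the vertical leaves \cite{Zo}. For Masur-Veech measures, Forni \cite{Fo1} proved that $\lambda_g>0$. Avila and Viana \cite{AV} proved the conjecture of Zorich and Kontsevich that all the inequalities are strict.

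Their theorem has been extended in several ways. The groups generated by Rauzy induction were determined by Avila, Matheus and Yoccoz \cite{AMY} and Guti\'errez-Romo \cite{Gu}. Matheus, M\"oller and Yoccoz \cite{MMY} and Eskin and Matheus \cite{EMa} gave simplicity criteria for Teichm\"uller curves. Bell, Delecroix, Gadre, Guti\'errez-Romo and Schleimer \cite{BDGGS} proved simplicity of the plus and minus spectra for all strata of quadratic differentials. For general $\cM$, Filip \cite{Fil} determined the number of zero exponents. A general framework for simplicity has been developed by Bader and Furman \cite{BF}.

These results concern measures with a local product structure, and they do not say how far apart the exponents are. There is a formula for the sum $\lambda_1+\cdots+\lambda_g$ \cite{EKZ}, but we know of no explicit lower bound valid for all the gaps, or for $\lambda_g$, in every genus.

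\subsection{Monodromy}

On a general $\cM$ the spectrum need not be simple, because the monodromy can force multiplicities. Let $G$ be the Zariski closure of the monodromy group acting on $H^1$. Passing to a finite cover changes neither entropies nor exponents, so we may take $G$ to be Zariski connected. It is semisimple (see \cite{Fil}).

Let $\kappa$ be the Cartan projection from $G$ to a closed Weyl chamber. For an ergodic measure $\nu$, the Cartan projection of the transport along a typical orbit of length $t$ is $t\vec\lambda(\nu)+o(t)$. This defines the \emph{Lyapunov vector} $\vec\lambda(\nu)$, and the exponents are the values at $\vec\lambda(\nu)$ of the restricted weights of $H^1$. The natural form of simplicity is that $\vec\lambda(\nu)$ lies on no wall of the chamber. For $G=\Sp(2g,\R)$ this says exactly that the exponents are distinct.

\subsection{Main results}

\begin{main}\label{t1}
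Let $\cM$ be an affine invariant manifold of complex dimension $D$. There is $\epsilon>0$ with the following property. If $\nu$ is the affine measure, or any ergodic $g_t$-invariant probability on $\cM_1$ with entropy $h(\nu)\ge D-\epsilon$, then
$$
\alpha(\vec\lambda(\nu))\ge\epsilon\quad\text{for every simple restricted root $\alpha$ of $G$.}
$$
\end{main}

Nothing is assumed about the support or the conditional measures of $\nu$. Some hypothesis on $\nu$ is needed even for strata, since there is a Teichm\"uller curve in genus three with $\lambda_2=\lambda_3=0$ \cite{Fo2}.

Let $p(T\cM)$ be the image of the tangent bundle of $\cM$ in $H^1$. On this flat bundle, and on its Galois conjugates, the monodromy is Zariski dense in the full symplectic group \cite[Corollary 1.7]{Fil}. The simple roots of these quotients of $G$ are simple roots of $G$, so we get:

\begin{cor}
For $\nu$ as in Theorem~\ref{t1}, the Lyapunov spectrum is simple on $p(T\cM)$ and on each of its Galois conjugates. In particular, on a component of a stratum, every ergodic measure of entropy at least $d-\epsilon$ has $2g$ distinct exponents.
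\end{cor}

By Chaika and Eskin \cite{CE}, the conclusion for the affine measure applies to every translation surface in almost every direction, with $\cM$ its orbit closure. We understand that simplicity for affine measures has been announced by Arana-Herrera, DeWitt, Eskin, Gadre, Guti\'errez-Romo, Lima, Matheus, Rafi and Schleimer. We have not seen a written account, and we claim no priority for that case of Theorem~\ref{t1}.

Our second result makes the theorem of Avila and Viana effective.

\begin{main}\label{t2}
There is an absolute constant $C$ such that, for the Masur-Veech measure on any connected component of any stratum in genus $g\ge2$,
$$
\lambda_k-\lambda_{k+1}\ge g^{-Ckg^2}\quad\text{for all }1\le k\le g.
$$
In particular, the exponents are at least $g^{-Cg^3}$ apart.
\end{main}

\begin{rem}
The smallest gap is at most $2/(2g-1)$, and one would like a lower bound polynomial in $1/g$. We do not obtain one: our estimate is essentially the probability of a single explicit renormalization pattern, which is exponentially small. The number $\epsilon$ in Theorem~\ref{t1} is not explicit.
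\end{rem}

\subsection{A motivation for the proof}

We keep the division of \cite{AV} into an abstract criterion and the construction of twisting and pinching words, but make both parts quantitative. Along a typical orbit one sees, with definite frequency, a fixed pinching word flanked by two random twisting words. The criterion shows that most of these occurrences add a definite amount to the gap, whatever the matrices between them. It is a variant of the pivoting technique of Gou\"ezel \cite{Go}, which P\'eneau \cite{Pe} adapted to independent random matrices. Explicit gaps under absolutely continuous noise were obtained by Bednarski, DeWitt and Quas \cite{BDQ}; here the noise is discrete.

The criterion comes with an exponential bound for the probability of failure. Hence there are too few orbits with a small gap to carry a measure of large entropy. This gives Theorem~\ref{t1}.

For Theorem~\ref{t2} we need short words. Repeating a cycle of the Rauzy diagram gives a power of a transvection. Only positive powers occur, but the matrices are polynomial in the exponents, so twisting can be tested at arbitrary real exponents. Pinching comes from twisting along $k$ disjoint closed curves, in the spirit of the Lagrangian degenerations of \cite{Fo1}.

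\subsection{Outline of the paper}

Section~\ref{s2} collects linear algebra. Section~\ref{s3} builds a Markov model on any affine invariant manifold. Section~\ref{s4} defines twisting and pinching and derives them from Zariski density. Sections~\ref{s5} and~\ref{s6} construct explicit words for strata. Section~\ref{s7} states the criterion and deduces both theorems. The criterion is proved in Appendix~\ref{sA}.

\section{General background}\label{s2}

\subsection{Singular values}

For an automorphism $X$ of a Euclidean space, with singular values $\sigma_1\ge\sigma_2\ge\cdots$, put
$$
\gap(X)=\ln(\sigma_1/\sigma_2)=2\ln\|X\|-\ln\|\wedge^2X\|.
$$
Then $\gap(\wedge^kX)=\ln(\sigma_k/\sigma_{k+1})$. Replacing $X$ by $YXZ$ changes this number by at most $\ln(\|Y\|\|Y^{-1}\|\|Z\|\|Z^{-1}\|)$. If $X-\id$ has rank at most $k$, then $\sigma_{k+1}\le1$.

A \emph{top pair} of $X$ is a pair $(u,f)$ of unit vectors with $Xf=\|X\|u$. For such a pair, $X^*u=\|X\|f$, and the operator $X/\|X\|-\la f,\cdot\ra u$ has norm $e^{-\gap(X)}$.

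\subsection{Symplectic spaces}

Given an alternating form $\omega$, define the transvection $T_v^t(w)=w+t\,\omega(v,w)v$. We have $T_{cv}^t=T_v^{c^2t}$, and $XT_v^tX^{-1}=T_{Xv}^t$ whenever $X$ preserves the form. Since $T_v^t-\id$ has rank at most one, $\wedge^kT_v^t$ is affine in $tv\otimes v$, and $\|\wedge^kT_v^t\|\le\|T_v^t\|$.

Let $(H,\omega)$ be symplectic of dimension $2g$. An inner product is \emph{adapted} if $\omega(v,w)=\la Jv,w\ra$ for an orthogonal complex structure $J$. For $k\le g$, let $\cX_k\subset\wedge^kH$ be the cone of products $v_1\wedge\cdots\wedge v_k$ of pairwise $\omega$-orthogonal vectors. It is invariant under symplectic maps $X$ and their adjoints. By the Cartan decomposition, $\wedge^kX$ has a top pair in $\cX_k$. Also $\|X^{-1}\|=\|X\|$.

\begin{lemma}\label{frames}
For unit vectors $v,z\in\cX_k$ there are unit vectors $v_1,\dots,v_{6k}\in H$ and numbers $|t_i|\le1$ such that $\wedge^k(T_{v_1}^{t_1}\cdots T_{v_{6k}}^{t_{6k}})\,v=z$.
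\end{lemma}

\begin{proof}
Regard $H$ as a Hermitian space. Then $v$ and $z$ are the products of two unitary $k$-frames. A unit vector $x$ can be sent to another one $x'$ by a rotation of the complex line through $x-x'$, extended by the identity on its orthogonal complement. Hence $k$ such rotations send the first frame to the second, one vector at a time. Each is the square of a rotation by an angle $|\phi|\le\pi/2$. The latter is a product of three shears with coefficients $\pm\tan(\phi/2)$ and $\pm\sin\phi$.
\end{proof}

\subsection{Polynomials}

By Chebyshev's inequality, a polynomial $\psi$ of degree at most $n$ satisfies
\begin{equation}\label{cheb}
\max_{[0,s_0]}|\psi|\ge(s_0/4)^n|\psi(1)|\quad\text{for }0<s_0\le1.
\end{equation}

\begin{lemma}\label{anti}
Let $\varphi:\R^n\to\R$ be affine in each variable. Let $t_1,\dots,t_n$ be independent, each uniform on a set of $Q$ integers of absolute value at most $Q+1$. With probability at least $1-n/Q$,
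$$
|\varphi(t)|\ge(8Q+8)^{-n}\max_{[-1,1]^n}|\varphi|.
$$
\end{lemma}

\begin{proof}
Some coefficient of $\varphi$ has absolute value at least $2^{-n}\max_{[-1,1]^n}|\varphi|$. We substitute the variables one at a time. It suffices to see that $|a+bt|\ge\max(|a|,|b|)/(4Q+4)$ for all but one of the values of $t$. If $|a|\ge2(Q+1)|b|$, then $|a+bt|\ge|a|/2$. Otherwise, $|a+bt|\ge|b|/2$ for all integers $t$ with at most one exception.
\end{proof}

\subsection{Semisimple groups}\label{ss}

Let $G$ be a Zariski connected semisimple real algebraic group. We use two facts from \cite[Chapter 6]{BQ}. First, for each simple restricted root $\alpha$ there is an irreducible algebraic representation $\rho_\alpha$, on a Euclidean space, with $\gap(\rho_\alpha(X))=\alpha(\kappa(X))$ for all $X\in G$. Second, every Zariski dense subsemigroup contains a loxodromic element $X$, so that $\alpha(\kappa(X^n))\to\infty$ for every $\alpha$.

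\section{Rauzy classes and affine manifolds}\label{s3}

\subsection{Rauzy diagrams}

We follow \cite[Section 3]{AV}, with transposed matrices. A vertex $\pi$ is an irreducible pair of orderings, the top and bottom rows, of an alphabet $\cA$ of $d$ letters. Two arrows leave it. For the top arrow, the last top letter $x$ \emph{wins} and the last bottom letter $y$ \emph{loses}; then $y$ is moved to the place just after $x$ in the bottom row. The bottom arrow is symmetric.

The matrix $B$ of an arrow sends $e_y$ to $e_y+e_x$, where $x$ wins and $y$ loses, and fixes the other basis vectors of $\R^\cA$. For paths we put $B_{vw}=B_vB_w$. We write $|\cdot|$ for the $\ell^1$ norm and its operator norm, and $r(w)=\ln|B_w|$. The function $r$ is subadditive, and does not decrease when a path is extended at either end.

Define an alternating form by $\omega_\pi(e_x,e_y)=1$ if $x$ comes after $y$ in the top row and before it in the bottom row, and $\omega_\pi(e_x,e_y)=0$ if the two orders agree. If $w$ goes from $\pi$ to $\pi'$, then $\omega_\pi(B_w\cdot,B_w\cdot)=\omega_{\pi'}$. The quotient $H_\pi=\R^\cA/\ker\omega_\pi$ is symplectic of dimension $2g$.

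Successive top arrows rotate the bottom letters that follow the winner $x$, and first return to $\pi$ when each of these has lost once. We call this loop the \emph{top cycle}. Its matrix is $T_{e_x}^1$. Likewise, the bottom cycle with winner $x$ has matrix $T_{e_x}^{-1}$. A \emph{segment} is an initial part of a cycle, possibly empty or complete. Its matrix satisfies $|B|\le2$. One can go back from the end of a segment to its start by another segment, namely the rest of the cycle.

A vertex is \emph{standard} if the first letter of each row is the last of the other. The next lemma counts the steps in Rauzy's classical argument.

\begin{lemma}\label{moves}
From any vertex, at most $d$ segments suffice to make a given letter last in some row, and at most $d$ segments suffice to reach a standard vertex.
\end{lemma}

\begin{proof}
Consider the position of the last letter of each row in the other row, and let $n\le d-1$ be the smaller one. Say it is the bottom position of the last top letter $x$. If $n>1$, irreducibility gives a letter after $x$ in the bottom row whose top position is less than $n$. A top segment makes it last, and so decreases $n$. If $n=1$, a top segment can make any letter other than $x$ last in the bottom row.
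\end{proof}

\subsection{Zippered rectangles}

We recall some standard facts \cite{Ve,Yo}. Let $\widehat\cH$ be the finite cover of a stratum obtained by marking an outgoing horizontal separatrix. Let $\Theta_\pi$ be the convex cone of $\tau\in\R^\cA$ whose first $d-1$ partial sums are positive along the top row and negative along the bottom row.

The sides $\xi_x+i\tau_x$, with $(\xi,\tau)\in\R_+^\cA\times\Theta_\pi$, define a point of $\widehat\cH$ of area $|\omega_\pi(\xi,\tau)|$. These are period coordinates, and the flow is $(e^t\xi,e^{-t}\tau)$. Rauzy induction follows the arrow whose winner has larger $\xi$-coordinate than its loser. It replaces $(\xi,\tau)$ by $(B^{-1}\xi,B^{-1}\tau)$, without changing the point of $\widehat\cH$. The space $H_\pi$ is identified with $H^1$, and $B_w$ with the flat transport backwards along the flow.

A point with no horizontal or vertical saddle connection has such presentations. Up to renaming the letters, they form one bi-infinite orbit of the induction, along which $|\xi|$ decreases from $\infty$ to $0$. We identify vertices that differ by a renaming, and include the renaming in the matrix of a loop. Every long enough path $w$ starting at a given point of such an orbit is \emph{strongly positive} \cite[Section 4.1]{AGY}. This means that $B_w$ has positive entries and $B_w^{-1}$ sends the closure of the initial cone $\Theta$, minus the origin, into the final one.

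\subsection{The Markov model}\label{model}

Let $\cM$ have complex dimension $D$, and let $\cN\to\cM$ be a connected finite cover that maps to $\widehat\cH$. Let $\Gamma$ be its monodromy group. The flow on $\cN_1$ is ergodic, by the Hopf argument.

Pull $\cN$ back to $\R_+^\cA\times\Theta_\pi$, and call the connected components \emph{sheets}. The immersion is proper and locally linear, and the cone is convex. So each sheet maps bijectively onto the intersection of the cone with $L\times L$, for some subspace $L\subset\R^\cA$ of dimension $D$.

The points of a sheet that follow a given arrow form a convex set, so they all go to the same sheet. If $L'$ is the subspace of that sheet, then $BL'=L$. Thus the sheets are the vertices of a countable diagram, which is strongly connected by ergodicity. A path $w$ in this diagram is followed exactly by the points with $\xi\in B_w(L'\cap\R_+^\cA)$, where $L'$ belongs to its final sheet.

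Fix a sheet $\Xi$, with subspace $L$, and a path $\gamma$ from $\Xi$ such that $B_\gamma$ has positive entries. Put
$$
\Delta=\{\xi\in L\cap B_\gamma\R_+^\cA:|\xi|=1\},\qquad
\Sigma=\{(\xi,\tau)\in\Xi:\xi\in\Delta,\ \text{area}=1\}.
$$
Then $\Sigma$ is a cross-section of the flow. Let $\cW$ be the monoid of loops $w$ at $\Xi$ such that $w\gamma$ begins with $\gamma$. It contains every loop that begins with $\gamma$. It is the free monoid on the countable set $\Lambda$ of first return loops, which we call \emph{symbols}.

For $w\in\cW$, the matrix $B_w$ preserves $L$ and maps $\Delta$ projectively onto a subset $\Delta_w$. By recurrence, the $\Delta_l$ with $l\in\Lambda$ partition $\Delta$ up to a null set. So normalized Lebesgue measure on $\Delta$ defines a probability $\mu$ on itineraries $l_1l_2\cdots$. We write $\mu(w)$ for the measure of $\Delta_w$.

\begin{lemma}\label{product}
Let $K=\sup\{(\xi_x/\xi'_x)^D:\xi,\xi'\in\Delta,\ x\in\cA\}$. For all $v,w\in\cW$ we have $\mu(w)\ge e^{-Dr(w)}$ and
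\begin{equation}\label{aps}
K^{-1}\mu(v)\mu(w)\le\mu(vw)\le K\mu(v)\mu(w).
\end{equation}
\end{lemma}

\begin{proof}
The Lebesgue measure of $\cN$ is globally defined, so $B_v|L$ has determinant $\pm1$. The Jacobian of its projective action on $\Delta$ is therefore $|B_v\xi|^{-D}$. This is at least $e^{-Dr(v)}$, and varies by a factor at most $K$. Its averages over $\Delta$ and $\Delta_w$ are $\mu(v)$ and $\mu(vw)/\mu(w)$.
\end{proof}

The time taken to follow $w\in\cW$ differs from $r(w)$ by a bounded amount, because $\Delta$ is relatively compact in the open simplex. It is at least $\ln2$ if $w$ has as many symbols as $\gamma$ has arrows. Hence any ergodic measure whose typical orbits meet $\Sigma$ induces a finite measure on $\Sigma$, and has a finite positive mean return time.

Write $\bar r$ for the mean return time of the affine measure. Inducing multiplies the Lyapunov vector by $\bar r$. So, when the Zariski closure $G$ of $\Gamma$ is connected,
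\begin{equation}\label{induce}
\tfrac1j\,\kappa(B_{l_1\cdots l_j})\to\bar r\,\vec\lambda(\mm)\quad\text{$\mu$-almost everywhere.}
\end{equation}
In the same way, $\frac1j\ln\sigma_k(B_{l_1\cdots l_j}|H_\pi)\to\bar r\lambda_k$ for any $\cN$.

\subsection{The group generated by the returns}

For strata, the following is contained in the flow group theorem of \cite{BDGGS}.

\begin{lemma}\label{flowgroup}
The maps $B_w|H_\pi$, $w\in\cW$, generate the group $\Gamma$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the group they generate. Let $\widetilde\cN$ be the connected Galois cover of $\cN_1$ with group $\Gamma$, and fix a lift $\widetilde\Sigma$ of $\Sigma$. Almost every orbit in $\widetilde\cN$ crosses translates $h\widetilde\Sigma$ at arbitrarily large positive and negative times. Consecutive elements $h$ differ on the right by an element of $\Gamma_0$. So the coset $c(x)=h\Gamma_0$ depends only on the orbit of $x$, and $c(hx)=hc(x)$.

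Suppose $x$ is typical and $y$ is a nearby typical point of its strong stable leaf. The distance between $g_tx$ and $g_ty$ tends to zero along the times when $g_tx$ lies over a fixed compact set \cite[Sections 4 and 5]{AG}. Since $\Sigma$ is an open transversal, the two orbits eventually cross the same translate of $\widetilde\Sigma$. Thus $c(x)=c(y)$. The same holds along strong unstable leaves.

These two foliations and the flow are smooth and complementary. By Fubini's theorem, $c$ is almost everywhere locally constant, hence constant. Equivariance gives $\Gamma_0=\Gamma$.
\end{proof}

\subsection{Exponential tails}

For strata the next estimate is due to Avila, Gou\"ezel and Yoccoz \cite{AGY}. We deduce it in general from the theorem of Avila and Gou\"ezel \cite{AG} that $\SL(2,\R)$ has a spectral gap on the space $L^2_0(\cM_1,\mm)$ of functions with mean zero.

\begin{lemma}\label{tails}
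There is $s>0$ such that $\sum_{l\in\Lambda}\mu(l)e^{sr(l)}<\infty$.
\end{lemma}

\begin{proof}
We first show that, for any non-empty open set $U\subset\cM_1$, the set of points whose orbits avoid $U$ during $[0,2n]$ has measure exponentially small in $n$. Choose a non-empty open set $U'$ and a neighborhood $O$ of the identity in $\SL(2,\R)$ with $OU'\subset U$. Let $F=\cM_1\setminus U'$.

Apply the shadowing lemma for the geodesic flow of the hyperbolic plane. It gives a small ball $O'$ around the identity with the following property. For any $k_1,\dots,k_n\in O'$, writing $y_j=k_jg_1\cdots k_1g_1$, there are $h\in\SL(2,\R)$ and times $t_j\in[0,2n]$ with $g_{t_j}h\in Oy_j$ for $1\le j\le n$.

If the orbit of $hx$ avoids $U$ during $[0,2n]$, then $y_jx\in F$ for all $j$. Since $h$ preserves $\mm$, the measure to be estimated is at most $\mm\{x:y_jx\in F\text{ for all }j\}$. Average this bound over independent uniform choices of the $k_j$. The result is at most $\|P1_F\|^n$, where $P\varphi(x)$ is the mean of $\varphi(kg_1x)$ over $k\in O'$, and $1_F$ acts by multiplication. By the spectral gap, $P$ has norm $\beta<1$ on $L_0^2$. Therefore
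$$
\|P1_F\|^2\le\mm(F)+\beta^2(1-\mm(F))<1,
$$
which proves the claim.

Now take a point of $\cM_1$ all of whose lifts to $\cN_1$ have forward orbits crossing $\Sigma$. It has a neighborhood $U$ all of whose lifts cross $\Sigma$ within a bounded time. So the time needed to hit $\Sigma$ has exponential tails on $\cN_1$. By the suspension description of the measure, the same holds for the return time on $\Sigma$. Finally, the induced measure on $\Sigma$ projects to a measure on $\Delta$ with density bounded below.
\end{proof}

\section{Twisting and pinching}\label{s4}

Let $A$ be a morphism from a monoid $\cW$ to the automorphisms of a Euclidean space $V$. Fix a cone $\cX\subset V$, invariant under all $A(w)$, that contains a top pair of every $A(w)$. We will use $\cX=V$ and $\cX=\cX_k$.

\begin{definition}
A finite family $S$ in $\cW$, repetitions allowed, is \emph{$(\eta,\delta)$-twisting} if, for all unit vectors $v,z\in\cX$, the proportion of $a\in S$ with $|\la z,A(a)v\ra|<\delta$ is at most $\eta$. Put $\|S\|=\max_{a\in S}\|A(a)\|$. An element $p\in\cW$ is \emph{pinching} for $S$ if
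$$
\gap(A(p))\ge8\ln(2\|S\|^2/\delta^2).
$$
\end{definition}

\begin{lemma}\label{zariski}
In the setting of Section~\ref{model}, assume that the Zariski closure $G$ of $\Gamma$ is connected. Let $A(w)=\rho_\alpha(B_w)$ and $\cX=V$. For every $\eta>0$ there are $\delta>0$, an $(\eta,\delta)$-twisting family, and a pinching word for it.
\end{lemma}

\begin{proof}
The Zariski closure of a semigroup of invertible matrices is a group. So Lemma~\ref{flowgroup} shows that the $B_w$ are Zariski dense in $G$.

Let $\mathcal E$ be the linear span of $\rho_\alpha(G)$, and $e$ its dimension. Since $G$ is an irreducible variety, $A(\cW)$ is not contained in a finite union of proper subspaces of $\mathcal E$. Hence we can choose successively $n\ge e/\eta$ words $a_i$ such that any $e$ of the $A(a_i)$ are linearly independent.

For unit vectors $v,z$, the functional $X\mapsto\la z,Xv\ra$ is non-zero on $\mathcal E$, by irreducibility of $\rho_\alpha$. It therefore vanishes on fewer than $e$ of the $A(a_i)$. The $e$-th smallest of the numbers $|\la z,A(a_i)v\ra|$ is thus a positive continuous function of $(v,z)$, and we let $\delta$ be its minimum. For $p$, take a large power of a word whose matrix is loxodromic.
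\end{proof}

\section{Twisting of Rauzy monoids}\label{s5}

In this section and the next, $\cM$ is a component of a stratum and $\cN$ is a component of its preimage in $\widehat\cH$. Thus $D=d$, and the sheets are the vertices of a Rauzy class. We fix $1\le k\le g$. All implied constants are absolute.

\subsection{Choice of vertex and norm}

Fickenscher \cite{Fic} proved that every Rauzy class contains a self-inverse permutation $\pi_1$. Let $\pi$ be a standard vertex reached from $\pi_1$ by at most $d$ segments. Let $E$ be its last top letter, and write $\omega=\omega_\pi$ and $H=H_\pi$. Then $\omega(e_E,e_x)=1$ for all $x\ne E$.

Let $\Omega$ be the matrix of $\omega$. Its singular values are at most $d$. The product of the squares of the non-zero ones is a positive integer, so these are at least $d^{1-d}$. Give $H$ the adapted inner product defined by the matrix $(\Omega^*\Omega)^{1/2}$, with norm $\|\cdot\|$. Then:
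\begin{itemize}
\item $\|e_x\|\le\sqrt d$ for every letter $x$;
\item each unit vector of $H$ has a lift $v\in\R^\cA$ with $|v|\le d^d$;
\item each loop $w$ at $\pi$ satisfies $\|B_w^{\pm1}\|\le d^d|B_w|$ on $H$.
\end{itemize}
We take $A(w)=\wedge^k(B_w|H)$ and $\cX=\cX_k$.

\subsection{Elementary loops}

Let $c$ be the top cycle at $\pi$. For $x\ne E$, write $c=u_xu'_x$, where $u_x$ is the shortest initial part at whose end $x$ is last in the bottom row. Let $c_x$ be the bottom cycle at that vertex. For $m,m'\ge1$ define the loop
$$
\zeta_x(m,m')=u_x\,c_x^m\,u'_x\,c^{m'}.
$$
The letter $x$ does not lose along $u_x$, so $B_{u_x}e_x=e_x$. Hence
\begin{equation}\label{zeta}
B_{\zeta_x(m,m')}=T_{e_x}^{-m}\,T_{e_E}^{m'+1}.
\end{equation}
Transvections of this kind also underlie the results of \cite{AMY,Gu}.

\begin{lemma}\label{box}
There is a loop $\gamma$ at $\pi$ such that $B_\gamma$ has positive entries, $|B_\gamma|\le e^{O(d)}$, and the constant of Lemma~\ref{product} satisfies $K\le e$.
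\end{lemma}

\begin{proof}
Let $\gamma_0$ be the concatenation of the loops $\zeta_x(1,1)$, $x\ne E$. Along it, $E$ loses to every other letter, and then beats every other letter in the final cycle $c$. So $B_0=B_{\gamma_0}$ has positive entries. Also $b=|B_0|\le2^{4d}$. Take $\gamma=\gamma_0c^m\gamma_0$ with $m=2db^2$.

Let $\xi\ge0$ with $|\xi|=1$. Then $B_c^mB_0\xi=B_0\xi+ms\,e_E$ for some $s\ge1$. So each coordinate of $B_\gamma\xi/(ms)$ is between $1$ and $1+b^2/m$ times the corresponding coordinate of $B_0e_E$. It follows that $K\le(1+b^2/m)^{2d}\le e$.
\end{proof}

We use this $\gamma$ to define $\Delta$, $\Sigma$ and $\cW$.

\subsection{The twisting family}

List the letters other than $E$ as $x_1,\dots,x_{d-1}$. A \emph{round} is a concatenation of loops
$$
\zeta_{x_1}\cdots\zeta_{x_{d-1}}\,\zeta_{x_{d-1}}\cdots\zeta_{x_1},
$$
each with its own parameters. By \eqref{zeta}, its matrix is a product of $4(d-1)$ transvections in fixed directions. We may evaluate this product at real exponents.

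\begin{lemma}\label{round}
If $y\in\R^\cA$, $|y|\le1/4$ and $|s|\le1/2$, then $T_{e_E+y}^s$ is the value of the matrix of a round at some exponents in $[-1,1]$.
\end{lemma}

\begin{proof}
Rescaling the vector, we can write $T_{e_E+y}^s=T_{e_E+y'}^{s'}$ with $y'_E=0$, $|y'|\le1/3$ and $|s'|\le1$. Let $X=T_{e_{x_1}}^{t_1}\cdots T_{e_{x_{d-1}}}^{t_{d-1}}$. Setting the unused exponents to zero, we obtain $XT_{e_E}^{s'}X^{-1}=T_{Xe_E}^{s'}$ as a value of a round.

It remains to solve $Xe_E=e_E+y'$. We choose $t_{d-1},\dots,t_1$ in this order. At step $j$ the current vector is $v=e_E+\sum_{i>j}y'_{x_i}e_{x_i}$, so $|\omega(e_{x_j},v)|\ge2/3$. The choice $t_j=y'_{x_j}/\omega(e_{x_j},v)$ adds the next term, and $|t_j|\le1$.
\end{proof}

\begin{prop}\label{twist}
For $\eta=2^{-13}e^{-16}$ there is an $(\eta,\delta)$-twisting family $S\subset\cW$ such that $\delta^{-1}$, $\|S\|$ and all $|B_a|$, $a\in S$, are at most $d^{O(kd)}$.
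\end{prop}

\begin{proof}
Put $n=24k(d-1)$ and $Q=\lceil n/\eta\rceil=O(d^2)$. Let $S$ consist of $\gamma$ followed by $6k$ rounds, with all the parameters $m,m'$ ranging over $\{1,\dots,Q\}$. Then $B_a=B_\gamma U(t)$, where $U(t)$ is a product of $n$ transvections $T_{e_x}^{t_i}$ and the $t_i$ are distributed as in Lemma~\ref{anti}. Each transvection has $|T|\le Q+2$ and $\|\wedge^kT\|\le1+d(Q+1)$. Moreover $\|\wedge^kB_\gamma^{\pm1}\|\le d^{O(kd)}$. This bounds $\|S\|$ and $|B_a|$.

Let $v,z\in\cX_k$ be unit vectors. The vector $(\wedge^kB_\gamma)^*z$ has norm at least $d^{-O(kd)}$; let $z'\in\cX_k$ be its normalization. The function $\varphi(t)=\la z',\wedge^kU(t)v\ra$ is affine in each variable. By Lemma~\ref{anti}, it suffices to prove that $\max_{[-1,1]^n}|\varphi|\ge d^{-O(kd)}$.

Take $v_i$ and $t_i$ from Lemma~\ref{frames}, for the pair $v,z'$, and lift the $v_i$ so that $|v_i|\le d^d$. Put
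$$
\psi(s)=\Big\la z',\ \wedge^k\Big(\prod_{i=1}^{6k}T^{st_i}_{e_E+s(v_i-e_E)}\Big)v\Big\ra.
$$
This is a polynomial of degree at most $18k$, and $\psi(1)=1$. For $0\le s\le s_0=d^{-d}/8$, Lemma~\ref{round} shows that $\psi(s)$ is a value of $\varphi$ on $[-1,1]^n$. By \eqref{cheb}, the maximum is at least $(s_0/4)^{18k}$.
\end{proof}

\section{Pinching of Rauzy monoids}\label{s6}

\subsection{Isotropic orbits}

Name the letters of $\pi_1$ by their top positions. Their bottom positions are then given by an involution $\iota$ of $\{1,\dots,d\}$. The definition of the form gives $\omega_{\pi_1}(e_{\iota x},e_{\iota y})=-\omega_{\pi_1}(e_x,e_y)$. So both eigenspaces of $\iota$ in $\R^\cA$ are isotropic. Their images span $H_{\pi_1}$, so each image has dimension $g$. (This is Fickenscher's observation that self-inverse permutations are Lagrangian.)

The fixed space is spanned by the indicator vectors of the orbits of $\iota$. Choose $k$ of these vectors, $v_1,\dots,v_k$, with independent images in $H_{\pi_1}$.

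\begin{lemma}\label{euclid}
There is a path from $\pi_1$, made of $O(kd)$ segments, with the following property. For each $j$ it has an initial part $w_j$, at whose end some letter $y_j$ is last in one of the rows, such that $B_{w_j}e_{y_j}=v_j$.
\end{lemma}

\begin{proof}
A vertex and a vector $\xi$ of non-negative integers define a permutation of $\{1,\dots,|\xi|\}$, which exchanges blocks of lengths $\xi_x$. Each of its orbits has a \emph{visit vector}, counting its points in each block. Start at $\pi_1$ with $\xi=v_1+\cdots+v_k$. Then $|\xi|\le2k$, and the visit vectors are the $v_j$.

Call an arrow, with winner $x$ and loser $y$, \emph{allowed} if $\xi_x\ge\xi_y$. As in ordinary Rauzy induction, the permutation defined by the new vertex and $B^{-1}\xi$ is the first return map to the first $|\xi|-\xi_y$ points. No orbit is lost, and each visit vector $v$ becomes $B^{-1}v$.

While $\xi\ne0$, do the following. By Lemma~\ref{moves}, at most $d$ segments make a letter of positive length last in some row. Stop the first time this happens, so that all arrows used involve only zero lengths and are allowed. Say the letter is $x$ and it is last in the top row. Follow top arrows as long as the loser has length zero, for at most one cycle. There are two cases.
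\begin{enumerate}
\item A letter of positive length becomes last in the bottom row. Follow an allowed arrow; this decreases $|\xi|$.
\item All letters after $x$ in the bottom row have length zero. Then the block of $x$ consists of fixed points, with visit vector $e_x$. If $w$ is the path followed so far, $B_we_x$ is one of the $v_j$. Record $w_j=w$ and $y_j=x$, and set $\xi_x=0$. This deletes that orbit and does not affect the others.
\end{enumerate}
Each stage uses at most $d+2$ segments and decreases $|\xi|$. After at most $2k$ stages every orbit has been deleted, so every $v_j$ has been recorded.
\end{proof}

\subsection{The pinching word}

\begin{prop}\label{pinch}
For every integer $m\ge1$ there is $p\in\cW$ such that
$$
\ln|B_p|\le\ln m+O(kd\ln d)\quad\text{and}\quad\gap(A(p))\ge\ln m-O(kd\ln d).
$$
\end{prop}

\begin{proof}
Let $u_0$ be a path from $\pi$ to $\pi_1$ made of at most $d$ segments. Let $u$ be the loop at $\pi$ that follows $u_0$, then the path of Lemma~\ref{euclid}, and then goes back segment by segment. It has $O(kd)$ segments, so $|B_u|\le2^{O(kd)}$.

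At the end of each $w_j$, insert $m$ copies of the cycle with winner $y_j$. Let $p$ be $\gamma$ followed by the resulting loop. Put $v'_j=B_{u_0}v_j$. These vectors are pairwise $\omega$-orthogonal, so
$$
B_p=B_\gamma YB_u,\qquad Y=\prod_jT_{v'_j}^{\pm m}=\id+mN,\qquad N=\sum_j\pm\,\omega(v'_j,\cdot)\,v'_j.
$$
Since $|v'_j|\le2^{d+1}$, the bound for $|B_p|$ follows.

On $H$ we have $\sigma_{k+1}(Y)\le1$ and $\sigma_k(Y)\ge m\sigma_k(N)-1$. Let $F:\R^k\to H$ have columns $v'_j$, so that $\sigma_k(N)\ge\sigma_k(F)^2$. The integer matrix $(\omega(v'_j,e_x))_{j,x}$ has rank $k$, hence a minor of order $k$ with absolute value at least $1$. As $\|e_x\|\le\sqrt d$, this gives $\|\wedge^kF\|\ge d^{-k/2}$. Also $\|F\|\le e^{O(d)}$. Therefore
$$
\sigma_k(F)\ge\|\wedge^kF\|/\|F\|^{k-1}\ge e^{-O(kd)}.
$$
Thus $\gap(\wedge^kY)\ge\ln m-O(kd)$. Multiplying by $B_\gamma$ and $B_u$ changes this by $O(kd\ln d)$.
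\end{proof}

\section{Simplicity of the spectrum}\label{s7}

\subsection{An effective criterion}

Let $\Lambda$ be a countable set and $\cW$ the free monoid on it. Let $\mu$ be a probability on sequences $l_1l_2\cdots$ that gives positive measure to all cylinders and satisfies \eqref{aps}. This is the approximate product structure of \cite{AV}. Let $A$ and $\cX$ be as in Section~\ref{s4}.

\begin{main}\label{t3}
Let $S$ be $(\eta,\delta)$-twisting with $\eta\le2^{-13}K^{-16}$, and let $p$ be pinching for $S$. Put $R=\gap(A(p))$. Let $q$ be the least measure, and $\ell$ the greatest number of symbols, of the words $apb$ with $a,b\in S$. Then, for every $n\ge1$,
$$
\mu\Big\{\gap(A(l_1\cdots l_j))<\frac{qRn}{8K}\ \text{ for all }n\le j\le\ell n\Big\}\le2e^{-qn/(8K)}.
$$
In particular, $\limsup_j\frac1j\gap(A(l_1\cdots l_j))\ge qR/(8K\ell)$ almost everywhere.
\end{main}

\subsection{Proof of Theorem~\ref{t1}}

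Choose $\cN$ so that the Zariski closure $G$ of $\Gamma$ is connected, and fix a Markov model as in Section~\ref{model}. There are finitely many simple roots, so it suffices to treat one of them, $\alpha$. Let $A(w)=\rho_\alpha(B_w)$. By Lemma~\ref{zariski}, Theorem~\ref{t3} applies. With \eqref{induce}, it gives $\alpha(\vec\lambda(\mm))>0$.

It also gives $c\in(0,1)$ such that, for all large $j$,
\begin{equation}\label{ld1}
\mu\{\gap(A(l_1\cdots l_i))<cj\text{ for all }i\le j\}\le e^{-cj}.
\end{equation}
By Lemma~\ref{tails} and \eqref{aps}, the integral of $e^{sr(l_1\cdots l_j)}$ grows at most exponentially in $j$. So there is $\beta>0$ such that, for all large $t$,
\begin{equation}\label{ld2}
\mu\{r(l_1\cdots l_{\lceil\beta t\rceil})\ge t/2\}\le e^{-\beta t}.
\end{equation}
Fix $\epsilon>0$ with $(D+2)\epsilon<c\beta$ and $\epsilon\le\alpha(\vec\lambda(\mm))$. Let $\nu$ be ergodic with $\alpha(\vec\lambda(\nu))<\epsilon$. We must show that $h(\nu)<D-\epsilon$. We may lift $\nu$ to an ergodic measure on $\cN_1$.

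\smallskip\noindent\emph{Coding $\nu$.}
By recurrence, $\nu$-almost no surface has a horizontal or vertical saddle connection. So there are a sheet $\Xi'$ and a strongly positive path $\gamma'$ whose section $\Sigma'$ is crossed by $\nu$-almost every orbit. Let $\Lambda'$ be its set of symbols, $\nu'$ the induced probability, and $\bar r'$ the mean return time.

The two-sided itinerary of a point contains $\gamma'$ infinitely often in the future and in the past. By contraction of the Hilbert metrics of the cones, it determines $\xi$ and $\tau$. So the partition of $\Sigma'$ by symbols is generating. It has finite entropy, because $r$ is $\nu'$-integrable and $\sum_{l\in\Lambda'}e^{-Dr(l)}\le1$ by Lemma~\ref{product}. By Abramov's formula, the symbolic process has entropy $\bar r'h(\nu)$.

Choose a path $u$ from $\Xi$ to $\Xi'$ that begins with $\gamma$, and a path $v$ from $\Xi'$ to $\Xi$ that begins with $\gamma'$. For every word $w$ in $\Lambda'$, the loop $uwv$ belongs to $\cW$.

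\smallskip\noindent\emph{Counting typical words.}
Let $n$ be large and $t=n\bar r'$. We claim that at least $e^{(h(\nu)-\epsilon)t}$ words $w=l'_1\cdots l'_n$ satisfy:
\begin{enumerate}
\item $t/2\le r(w)\le(1+\epsilon)t$;
\item $\gap(A(w'))\le2\epsilon t$ for every loop $w'$ at $\Xi$ that is an initial part of $uwv$.
\end{enumerate}
By the Shannon-McMillan-Breiman theorem, it is enough that (1) and (2) hold with $\nu'$-probability tending to $1$. For (1) this is Birkhoff's theorem. For (2), the Oseledets theorem gives
$$
\gap(A(ul'_1\cdots l'_iv))=i\,\bar r'\alpha(\vec\lambda(\nu))+o(i).
$$
A loop $w'$ is either part of $u$, or of the form $ul'_1\cdots l'_iy$ with $y$ an initial part of $l'_{i+1}$ or of $v$. In the second case, its matrix differs from that of $ul'_1\cdots l'_iv$ by the factor $B_v^{-1}B_y$. This changes the gap by $o(n)$, since $\max_{i\le n}r(l'_i)=o(n)$ almost surely. The claim follows.

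\smallskip\noindent\emph{Conclusion.}
For these words $w$, the sets $\Delta_{uwv}$ are pairwise disjoint, since $w\gamma'$ determines the first $n$ returns to $\Sigma'$. By Lemma~\ref{product} and (1), their union has $\mu$-measure at least a constant times
$$
e^{(h(\nu)-\epsilon-D(1+\epsilon))t}.
$$
If $uwv$ has fewer than $j=\lceil\beta t\rceil$ symbols of $\Lambda$, then (1) shows that $\Delta_{uwv}$ lies in the set of \eqref{ld2}. Otherwise, (2) shows that it lies in the set of \eqref{ld1}, because $2\epsilon<c\beta$. So the union has measure at most $2e^{-c\beta t}$. Letting $n\to\infty$, we get
$$
h(\nu)\le D+(D+1)\epsilon-c\beta<D-\epsilon.\eqno\qed
$$

\subsection{Proof of Theorem~\ref{t2}}

Use the model of Section~\ref{s5}, for which $K\le e$, and the family $S$ of Proposition~\ref{twist}. Proposition~\ref{pinch}, with a suitable $m=d^{O(kd)}$, gives a pinching word $p$. We have $R\ge1$ and $|B_{apb}|\le d^{O(kd)}$ for all $a,b\in S$.

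Lemma~\ref{product} gives $q\ge d^{-O(kd^2)}$. Each arrow increases the sum of the entries of the matrix of a path, so $\ell\le d\max|B_{apb}|\le d^{O(kd)}$. By Theorem~\ref{t3},
\begin{equation}\label{almost}
\bar r\,(\lambda_k-\lambda_{k+1})\ge d^{-O(kd^2)}.
\end{equation}

It remains to bound $\bar r$. By Kac's formula, $\bar r=V/V_0$. Here $V$ is the Lebesgue measure of the set of surfaces of area at most $1$ in $\cN$, and $V_0$ is that of
$$
\{(\xi,\tau):\ \xi\in B_\gamma\R_+^\cA,\ 1\le|\xi|\le e,\ \tau\in\Theta_\pi,\ \text{area}\le1\}.
$$
Aggarwal \cite{Ag} proved that the volume of a stratum with zeros of orders $m_i$ is $(4+o(1))\prod(m_i+1)^{-1}$, uniformly as $g\to\infty$. So these volumes are bounded. The cover $\widehat\cH$ has degree less than $4g$, and hence $V=O(g)$.

The vectors $\xi$ above form a set of measure at least $(d!\,|B_\gamma|^d)^{-1}$. Put $\theta=1/(9d)$. Let $\tau$ range over the cube where the coordinate of the first top letter lies in $[d\theta,(d+1)\theta]$, that of $E$ lies in $[-(d+1)\theta,-d\theta]$, and the others lie in $[0,\theta]$. Since $\pi$ is standard, this cube is contained in $\Theta_\pi$. On it, the area is at most $|\xi||\tau|\le e/3<1$.

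Hence $V_0\ge e^{-O(d^2)}$ and $\bar r\le e^{O(d^2)}$. Together with \eqref{almost} and $d\le4g$, this proves the theorem.\qed

\appendix

\section{Proof of Theorem~\ref{t3}}\label{sA}

Let $Z=A(p)$, and let $(u,f)$ be a top pair of $Z$ in $\cX$. Put $\varepsilon=\delta^2/\|S\|^2\le1$, so that $R\ge8\ln(2/\varepsilon)$.

\subsection{Aligned products}

\begin{lemma}\label{aligned}
Let $r\ge1$, and let $Y_0,\dots,Y_r$ be automorphisms of $V$ with
$$
\|Y_0u\|\ge\varepsilon\|Y_0\|,\qquad
|\la f,Y_iu\ra|\ge\varepsilon\|Y_i\|\quad(0<i<r),\qquad
\|Y_r^*f\|\ge\varepsilon\|Y_r\|.
$$
Then $\gap(Y_0ZY_1\cdots ZY_r)\ge rR/2$.
\end{lemma}

\begin{proof}
We may assume that $Z$ and all the $Y_i$ have norm $1$. Say that a vector has \emph{size} $|s|$ if it is written as $s(u+u')$ with $\|u'\|\le\varepsilon/2$.

Suppose that $\|y\|\le2$ and $|\la f,y\ra|\ge\varepsilon/2$. Then $\|Zy-\la f,y\ra u\|\le2e^{-R}\le\varepsilon^2/4$, so $Zy$ has size at least $\varepsilon/2$. This applies to $y=Y_rv$ for a suitable unit vector $v$. It also applies to $y=Y_i(u+u')$ when $0<i<r$ and $\|u'\|\le\varepsilon/2$.

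By induction, $ZY_1\cdots ZY_rv$ has size at least $(\varepsilon/2)^r$. Applying $Y_0$, we see that the whole product has norm at least $(\varepsilon/2)^{r+1}$. Its second exterior power has norm at most $e^{-rR}$. So its gap is at least $rR-2(r+1)\ln(2/\varepsilon)\ge rR/2$.
\end{proof}

\subsection{Merging bad intervals}

\begin{lemma}\label{merge}
Let $m\ge1$, and fix any $w_0,\dots,w_m\in\cW$. Let $a_1,b_1,\dots,a_m,b_m$ be independent and uniform in $S$. With probability at least $1-4^m(2\eta)^{m/4}$,
$$
\gap\big(A(w_0\,a_1pb_1\,w_1\cdots a_mpb_m\,w_m)\big)\ge mR/4.
$$
\end{lemma}

\begin{proof}
Write the product as $X_0ZX_1\cdots ZX_m$, where $X_i=A(b_iw_ia_{i+1})$ and the words $b_0$ and $a_{m+1}$ are empty. For an interval of integers $I=[i,j]\subset[0,m]$, put $X_I=X_iZ\cdots ZX_j$.

Call $I$ \emph{good} if $X_I$ satisfies the appropriate hypothesis of Lemma~\ref{aligned}: the first if $i=0$, the last if $j=m$, and the middle one otherwise. By convention, $[0,m]$ is good. The other intervals are \emph{bad}.

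\smallskip\noindent\emph{One interval.}
We claim that, given all the variables other than $b_i$ and $a_{j+1}$, the interval $I$ is bad with probability at most $2\eta$. Write $X_I=A(b_i)YA(a_{j+1})$, and let $(u',f')$ be a top pair of $Y$ in $\cX$.

If $j<m$, then with probability at least $1-\eta$ the vector $v=YA(a_{j+1})u\in\cX$ satisfies
$$
\|v\|\ge\|Y\|\,|\la f',A(a_{j+1})u\ra|\ge\delta\|Y\|.
$$
This settles the case $i=0$. If also $i>0$, then $|\la f,A(b_i)v\ra|\ge\delta\|v\|$ with conditional probability at least $1-\eta$. Since $\|X_I\|\le\|S\|^2\|Y\|$, the interval is then good. If $j=m$, use $\|X_I^*f\|\ge\|Y\|\,|\la f,A(b_i)u'\ra|$. This proves the claim.

\smallskip\noindent\emph{The merging process.}
Start from the partition of $[0,m]$ into single points. While the partition contains a bad interval, record one and merge it with its neighbors, of which there are one or two. The process ends with a partition into $r+1$ good intervals. If $r\ge m/2$, Lemma~\ref{aligned} gives the conclusion. Otherwise, more than $m/4$ bad intervals have been recorded.

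Any two recorded intervals are nested or disjoint, and none is $[0,m]$. Their left endpoints other than $0$ are distinct, and so are their right endpoints other than $m$. A family with these properties is determined by these two sets of endpoints, by matching brackets; the unmatched brackets belong to the intervals that reach $0$ or $m$. So there are at most $4^m$ such families.

Fix one of them, and examine its intervals in order of increasing length. An interval examined before $[i,j]$ does not contain $i$ unless $i=0$, and does not contain $j$ unless $j=m$. So it does not involve the random words $b_i$ and $a_{j+1}$. By the claim, a family of more than $m/4$ intervals is entirely bad with probability at most $(2\eta)^{m/4}$. Summing over the families proves the lemma.
\end{proof}

\subsection{Conclusion of the proof}

Cut a $\mu$-random sequence into pieces, using additional randomness. At each step choose $(a,b)$ uniformly in $S\times S$. If the unread part of the sequence begins with $apb$, then with probability $q/\mu(apb)$ cut off this word and declare a \emph{success}. In all other cases cut off the next $\ell$ symbols.

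A given outcome of the first $n$ steps, with pieces $c_1,\dots,c_n$, has probability $\mu(c_1\cdots c_n)\prod\phi_i$. For a success with pair $(a,b)$, the factor is
$$
\phi_i=\frac{q}{(\#S)^2\,\mu(apb)}.
$$
For a failure, $\phi_i$ depends only on $c_i$, since every word $apb$ has at most $\ell$ symbols.

By \eqref{aps}, each step is a success with conditional probability at least $q/K$. By Chernoff's bound, the number $m$ of successes in $n$ steps is at least $qn/(2K)$, except with probability $e^{-qn/(8K)}$.

Now condition on which steps are successes, and on the pieces cut at the other steps. The word read so far is $w_0\,a_1pb_1\,w_1\cdots a_mpb_m\,w_m$, with the $w_i$ fixed. By \eqref{aps}, its measure is within a factor $K^{2m}$ of $\prod\mu(w_i)\prod\mu(a_ipb_i)$. The second product is cancelled by the factors $\phi_i$. Hence the conditional law of the pairs $(a_i,b_i)$ has density at most $K^{4m}$ with respect to the uniform law.

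By Lemma~\ref{merge}, the gap of this word is at least $mR/4$, except with conditional probability
$$
\big(4K^4(2\eta)^{1/4}\big)^m\le2^{-m}.
$$
The word has between $n$ and $\ell n$ symbols. For $m\ge qn/(2K)$ we have $mR/4\ge qRn/(8K)$ and $2^{-m}\le e^{-qn/(8K)}$. This proves the inequality of the theorem. The last assertion follows by the Borel-Cantelli lemma.\qed

\end{document}
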